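\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Rat}{{\mathcal R}}
\newcommand{\Had}{{\mathcal H}}
\newcommand{\Z}{{\mathbb Z}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Lower bounds on maximal determinants\\ of $\pm1$ matrices\\
without the Hadamard conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D(n)$ be the largest determinant of an $n\times n$ matrix with entries
$\pm1$, and let $\Rat(n):=D(n)/n^{n/2}$ be its ratio to the Hadamard bound.
We prove unconditionally that
\[\Rat(n)\ge e^{-r/2}-O(n^{-c}),\]
where $r\in\{0,1,2,3\}$ is the residue of $n$ modulo $4$ and $c>0$ is an
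absolute constant. Thus $D(n)\sim n^{n/2}$ as $n\to\infty$ through the
multiples of $4$, and $\Rat(n)$ is bounded below by a positive absolute
constant. Both statements were previously known only as consequences of the
Hadamard conjecture. For $r\ne0$ we also gain a factor $(\pi/2)^{r/2}$ over
the bound that had been deduced from that conjecture.
\end{abstract}

\section{Introduction}\label{sec:intro}

Write $D(n)$ for the maximum of $\det M$ over all $M\in\{\pm1\}^{n\times n}$,
and put $\Rat(n):=D(n)/n^{n/2}$. Hadamard's inequality~\cite{Hadamard} says
that $\Rat(n)\le1$, with equality exactly when there is a Hadamard matrix of
order~$n$. According to the \emph{Hadamard conjecture}, this happens whenever
$4\mid n$. We are concerned with what can be proved about $\Rat(n)$ for all
$n$ while the conjecture remains open.

Let $d$ be the distance from $n$ down to the nearest Hadamard order. Brent,
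Osborn and Smith~\cite{BOS1} showed that $\Rat(n)\ge\kappa_d>0$, with
$\kappa_d$ depending only on $d$. In later work~\cite{BOS2,BOS3} they obtained
$\Rat(n)\ge(2/(\pi e))^{d/2}$ for all sufficiently large $n$. The Hadamard
conjecture would give $d\le3$, but $d$ is not known to be bounded
(see~\S\ref{sec:gaps}). These results therefore leave open the possibility
that $\liminf\Rat(n)=0$, even along the multiples of~$4$.

We remove the dependence on $d$. Our main result,
Theorem~\ref{thm:main}, is that
\[\Rat(n)\ge e^{-r/2}-O(n^{-c}),\qquad r=n\bmod4,\]
for an absolute constant $c>0$. This is asymptotically sharp when $r=0$.
Table~\ref{tab:compare} compares it with the earlier lower bounds and with the
upper bounds of Barba~\cite{Barba}, Ehlich~\cite{Ehlich1,Ehlich2} and
Wojtas~\cite{Wojtas}. Rokicki \emph{et al}~\cite{Rokicki} conjectured that
$\Rat(n)\ge1/2$ for every $n$. Our bound proves this for all large
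$n\equiv0,1\pmod4$. It does not do so in the other two classes.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$r$ & \cite{BOS1,BOS2,BOS3}, assuming the & Theorem~\ref{thm:main}, & upper\\
    & Hadamard conjecture & unconditional & bound\\
\hline
$0$ & $1$ & $1$ & $1$\\
$1$ & $0.4839$ & $0.6065$ & $0.8578$\\
$2$ & $0.2342$ & $0.3679$ & $0.7358$\\
$3$ & $0.1133$ & $0.2231$ & $0.6545$\\
\hline
\end{tabular}
\caption{Limits of bounds on $\Rat(n)$ as $n\to\infty$ with $n\equiv r\pmod 4$.}
\label{tab:compare}
\end{table}

Two other approximate forms of the Hadamard conjecture were proved recently.
Alexeev, Jasper and Mixon~\cite{AJM} found $\pm1$ matrices of every large order
with condition number at most $1+n^{-\alpha}$, for any $\alpha<17/92$. This
bound implies only $\Rat(n)\ge\exp(-O(n^{1-2\alpha}))$. Young~\cite{Young}
constructed $n-O(n^{3/4})$ mutually orthogonal $\pm1$ rows of length $n$
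whenever $4\mid n$. For the determinant one must also control the missing
rows, since each of them could cost a constant factor.

Like the authors of~\cite{AJM,JM}, we build orthogonal matrices whose entries
are close to $\pm n^{-1/2}$, and round them at the end. We need the
\emph{sum} of the $n^2$ squared errors to tend to zero, and
Theorem~\ref{thm:flat} achieves this for $4\mid n$. The basic step assembles a
matrix of order $n$ from $\rho^2$ matrices of order about $n/\rho^2$. Their
orders may differ slightly, and this freedom lets us reach $n$ exactly. All
but one of them are Hadamard matrices whose orders are divisible by a suitable
power of two. The remaining one is supplied recursively. After a bounded
number of steps we arrange for it to be a Paley matrix. The use of a Paley
order to carry the residue of $n$ modulo a power of two also occurs
in~\cite{Young}. For $r\ne0$ we add a border of width $r$ and use the Schur
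complement, as in~\cite{BOS1}, but our border is explicit rather than random.

In \S\ref{sec:gaps} we collect the Hadamard orders that we need, and
\S\ref{sec:lemmas} contains notation and three lemmas. The basic step is
described in \S\ref{sec:construction}, and the theorems are proved in
\S\ref{sec:main}.

\section{Gaps between Hadamard orders}\label{sec:gaps}

Let $\Had$ be the set of orders of Hadamard matrices.
Seberry~\cite{Seberry} proved that $2^tv\in\Had$ for some $t=O(\log v)$, and the
implied constant was reduced by Craigen~\cite{Craigen},
Livinskyi~\cite{Livinskyi}, and Du and Jiang~\cite{DJ}. It is now known that
$t=o(\log v)$ suffices; see Mark~\cite{Mark} and Young~\cite[Lemma~2]{Young}.
Gaps of size $n^{o(1)}$ had also been announced by Smith
(see~\cite[\S2]{BOS1}). As reported in~\cite{DKKOS},
Kolpakov~\cite{Kolpakov} claims a much smaller bound on $t$, which still tends
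to infinity with $v$.

We need only $t=o(\log v)$. For completeness we include a proof, which is a
variant of the one in~\cite{Young} and is not new.

\begin{lemma}\label{lem:gaps}
For $x\ge2$ there is a power of two $f(x)\ge8$, with $f(x)=x^{o(1)}$ as
$x\to\infty$, such that every positive multiple of $f(x)$ up to $x$ lies in
$\Had$.
\end{lemma}
\begin{proof}
Put $F^*(z)=F(1/z)$. A Golay pair of length $l$ consists of two polynomials
$F_1,F_2$, each having $l$ consecutive coefficients $\pm1$ and no others, with
$F_1F_1^*+F_2F_2^*=2l$. Such pairs exist for $l=2^i10^j$, $i,j\ge0$, by
Turyn~\cite{Turyn}. Since $\log_210$ is irrational, the ratio of consecutive
numbers of this form tends to~$1$. The greedy algorithm therefore writes every
positive integer $v\le x$ as a sum of at most $s=o(\log x)$ of them.
Multiplying by powers of $z$, we obtain at most $2s$ polynomials $F$ whose
sets of exponents partition $\{1,\dots,2v\}$, with $\sum FF^*=2v$.

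Let $Z$ be the negacyclic shift of order $8v$, so that $Z^{8v}=-I$ and
$Z^T=Z^{-1}$. For each $F$ form the two matrices
\[F(Z)+ZF^*(Z),\qquad Z^{4v}\bigl(F(Z)-ZF^*(Z)\bigr).\]
Call the resulting matrices $A_1,A_2,\dots$; there are at most $4s$ of them.
Each exponent from $1-2v$ to $6v$ occurs exactly once, so their supports
partition the positions of an $8v\times8v$ matrix. They commute and satisfy
$A_i^T=Z^{-1}A_i$, whence $A_iA_j^T=A_jA_i^T$. Also $\sum A_iA_i^T=8vI$.

Let $E_1,\dots,E_{4s}$ be symmetric, pairwise anticommuting signed permutation
matrices of order $2^{4s}$ (the usual Kronecker products of real Pauli
matrices), and let $H$ be a Hadamard matrix of that order. Then
$\sum A_i\otimes E_iH$ has entries $\pm1$, and the mixed terms in its Gram
matrix cancel. Thus $2^{4s+3}v\in\Had$, and we take $f(x)=2^{4s+3}$.
\end{proof}

The other orders that we use come from primes.

\begin{proposition}[Paley~\cite{Paley}]\label{prop:Paley}
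If $p\equiv3\pmod4$ is prime, there is a matrix $S$ of order $p+1$, with zero
diagonal and all other entries $\pm1$, such that $S^T=-S$ and $SS^T=pI$. In
particular $I+S$ is a Hadamard matrix, so $p+1\in\Had$.
\end{proposition}

The following combination of the theorems of Hoheisel and Linnik goes back to
Fogels~\cite{Fogels}; see also~\cite{Gallagher,TZ}.

\begin{proposition}\label{prop:primes}
There is an absolute constant $\beta\in(0,1/100]$ such that, for all
sufficiently large $x$, every reduced residue class to any modulus at most
$x^\beta$ contains a prime in $[x,\,x+x^{1-\beta}]$.
\end{proposition}

\section{Notation and auxiliary results}\label{sec:lemmas}

A \emph{sign matrix} has all entries $\pm1$, and $J$ is an all-ones matrix.
A \emph{selector} is a matrix having exactly one nonzero entry in each row,
equal to $\pm1$. A selector times a sign matrix is a sign matrix. We write
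$\|\cdot\|$ for the Frobenius norm. The constants implied by $O(\cdot)$ and
$\ll$ are absolute.

For a real $l\times m$ matrix $V$ and $\lambda>0$, let $\varphi_\lambda(V)$ be
the minimum of $\|V-\lambda M\|$ over sign matrices $M$. Then
$\varphi_\lambda^2$ is additive over blocks, and
\begin{equation}\label{eq:rescale}
\varphi_\lambda(V)\le\varphi_\mu(V)+|\lambda-\mu|\sqrt{lm}.
\end{equation}
For an orthogonal matrix $U$ of order $n$ put
$\varphi(U):=\varphi_{1/\sqrt n}(U)$, and let $\delta(n)$ be the minimum of
$\varphi(U)$ over all such $U$. Thus $\delta(n)=0$ if and only if $n\in\Had$.
To \emph{scale} a Hadamard matrix is to divide it by the square root of its
order.

\begin{lemma}\label{lem:det}
If $U$ is orthogonal and $M$ is a sign matrix, both of order $n$, and
$\varepsilon:=\|U-n^{-1/2}M\|\le1/2$, then
$|\det M|\ge n^{n/2}\exp(-3\varepsilon^2)$.
\end{lemma}
\begin{proof}
Let $\sigma_i$ be the singular values of $n^{-1/2}M$. Then $\sum\sigma_i^2=n$
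and $\sum\sigma_i\ge n^{-1/2}\,{\rm Tr}(U^TM)$, so
$\sum(\sigma_i-1)^2\le\varepsilon^2$. For $\sigma\ge1/2$, Taylor's theorem
gives $\ln\sigma\ge(\sigma^2-1)/2-3(\sigma-1)^2$. Sum this over the
$\sigma_i$.
\end{proof}

The next notion is an approximate version of the closed sets of rows that are
used in switching Hadamard matrices~\cite{Orrick}.

\begin{definition}
Let $V$ consist of $d$ columns of an orthogonal matrix of order~$m$. These
columns are \emph{$\eta$-closed} if
\[\bigl\|VR-(d/m)^{1/2}\,\Sigma\bigr\|\le\eta\]
for some orthogonal $R$ of order $d$ and some $m\times d$ selector $\Sigma$.
The same term is applied to rows, by transposing.
\end{definition}

\begin{lemma}\label{lem:kron}
Let $H,H'$ be Hadamard matrices of orders $m,m'$, and let $Y=H\otimes H'$.
\begin{enumerate}
\item[(a)] After scaling, the columns of $Y$ split into $m$ sets of size $m'$,
each of them $0$-closed. The same holds for the rows.
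\item[(b)] If $m\ge m'$, there are sign vectors $\xi,\zeta$ with
$\xi^TY\zeta=(mm')^{3/2}(m'/m)^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take the sets $(\text{a column of }H)\otimes H'$ and
$R=H'^T/\sqrt{m'}$. For (b), write $y_{(s,i),(j,t)}=h_{sj}h'_{it}$ and put
$\xi_{(s,i)}=h_{si}$. The $(j,t)$ entry of $\xi^TY$ is $mh'_{jt}$ if $j\le m'$,
and is zero otherwise. Choose $\zeta$ to match these signs.
\end{proof}

Part (a) only gives orders divisible by $8$ when $m\ge2$ and $m'\ge4$. The
next lemma supplies large, nearly closed sets without this restriction. When
$q=p$, the matrix $K$ in its proof is a Hadamard matrix of
Williamson~\cite{Williamson}.

\begin{lemma}\label{lem:seed}
Let $p\equiv3\pmod4$ be prime, let $m,w\in\Had$ with $m\ge2$, and put $q=mw-1$
and $\varepsilon=|q-p|/\sqrt p$. There is an orthogonal matrix $P$ of order
$N=(p+1)q$, with $\varphi(P)\le\varepsilon$, of which some $w$ columns are
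$(\varepsilon+2\sqrt{w/p}\,)$-closed.
\end{lemma}
\begin{proof}
Take Hadamard matrices $H,H'$ of orders $m,w$ whose first rows and columns
consist of ones. Delete the first row and column of $H\otimes H'$ to obtain
$B$. Then $BB^T=(q+1)I-J$ and $BJ=JB^T=-J$. With $S$ as in
Proposition~\ref{prop:Paley}, define the sign matrix
\[K:=S\otimes B+I\otimes J\]
of order $N$. Since $S+S^T=0$,
\[KK^T=I\otimes\bigl(p(q+1)I+(q-p)J\bigr)=NI+(q-p)\,I\otimes(J-I).\]
Let $\sigma_i$ be the singular values of $N^{-1/2}K$, and let $P$ be an
orthogonal polar factor of $K$. Then
\[\|P-N^{-1/2}K\|^2=\sum(\sigma_i-1)^2\le\sum(\sigma_i^2-1)^2
=\frac{(q-p)^2(q-1)}{N}\le\varepsilon^2.\]

In the first block column of $K$, let $V$ be the $w$ columns that come from
$(\text{second column of }H)\otimes H'$. Apart from the $q$ rows in the
diagonal block, every row of $V$ is a row of $H'$ up to sign. Hence
$\|V-\Sigma H'\|\le2\sqrt{qw}$ for some selector $\Sigma$. Multiplying on the
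right by $H'^T/\sqrt{wN}$ shows that the corresponding columns of $P$ are as
claimed.
\end{proof}

\section{The construction}\label{sec:construction}

Fix $\rho\in\Had$, an integer $k\ge1$, and a set $\Gamma\subseteq\Z/\rho\Z$. A
\emph{cell} is a pair $(i,j)\in(\Z/\rho\Z)^2$. It lies on the \emph{diagonal}
$j-i$, and it is \emph{bordered} if $j-i\in\Gamma$. Suppose that we are given
the following.
\begin{enumerate}
\item[(i)] For each cell, an orthogonal matrix
\[U_{ij}=\begin{bmatrix}A_{ij}&B_{ij}\\ C_{ij}&E_{ij}\end{bmatrix}\]
of order $k+d_{ij}$, where $A_{ij}$ is $k\times k$. Here $d_{ij}>0$ for
bordered cells, and $d_{ij}=0$ for the others.
\item[(ii)] For each $\gamma\in\Gamma$, an orthogonal matrix $P_\gamma$ of order
$N_\gamma:=\sum_id_{i,i+\gamma}$. Its columns are divided into blocks $P_{ij}$
of $d_{ij}$ columns, one for each cell on the diagonal~$\gamma$.
\item[(iii)] For each bordered cell, a number $\eta_{ij}\le1$ such that either
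$P_{ij}$ is $\eta_{ij}$-closed, or the last $d_{ij}$ rows and the last $d_{ij}$
columns of $U_{ij}$ are both $\eta_{ij}$-closed.
\end{enumerate}
Put $\Delta:=\sum_{\gamma\in\Gamma}N_\gamma$ and $n:=\rho^2k+\Delta$.

Without borders, the construction below is a generalised Kronecker product of
the kind used by Di\c{t}\u{a}~\cite{Dita}. The treatment of the borders is
suggested by Wilson's construction for orthogonal Latin squares~\cite{Wilson},
in which ingredients of slightly different orders are combined.

\begin{lemma}\label{lem:glue}
If $\Delta\le k$, there is an orthogonal matrix $\Omega$ of order $n$ with
\begin{multline}\label{eq:glue}
\varphi(\Omega)^2\ll\sum_{i,j}\varphi(U_{ij})^2
+\sum_{\gamma\in\Gamma}\varphi(P_\gamma)^2\\
+\sum_{j-i\in\Gamma}\left(\eta_{ij}^2
+\frac{(d_{ij}-N_{j-i}/\rho)^2}{d_{ij}}\right)+\frac{\rho^2\Delta^2}{k}\,.
\end{multline}
Moreover, $\Omega$ has a submatrix of order $\rho^2k$ with entries
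\begin{equation}\label{eq:entries}
\omega_{(i,s,u),(j,t,v)}=\rho^{-1}h_{sj}\,h_{ti}\,(A_{ij})_{uv}
\qquad(i,j,s,t\in\Z/\rho\Z,\ \ 1\le u,v\le k),
\end{equation}
where $(h_{sj})$ is a Hadamard matrix of order $\rho$.
\end{lemma}
\begin{proof}
Start from the direct sum of all the $U_{ij}$, an orthogonal matrix of
order~$n$. Call the first $k$ rows and columns of each summand \emph{main}, and
the others \emph{border}. We apply three orthogonal transformations.
\begin{itemize}
\item For each $i$ and each $u\le k$, combine the $u$-th rows of the $\rho$
summands $U_{ij}$ with coefficients $\rho^{-1/2}h_{sj}$. Label the new rows
$(i,s,u)$.
\item For each $j$ and each $v\le k$, combine the $v$-th columns of the $\rho$
summands $U_{ij}$ with coefficients $\rho^{-1/2}h_{ti}$. Label the new columns
$(j,t,v)$.
\item For each $\gamma\in\Gamma$, multiply the $N_\gamma$ border rows from the
diagonal $\gamma$ on the left by the matrix whose blocks are $P_{ij}R_{ij}$.
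The $R_{ij}$ are orthogonal matrices chosen below. Treat the border columns in
the transposed manner, with their own choice of the $R_{ij}$.
\end{itemize}
The result is an orthogonal matrix $\Omega$ satisfying~\eqref{eq:entries}. We
estimate the contributions of its four blocks to $\varphi(\Omega)^2$. Put
$\bar k=n/\rho^2$. Both $\bar k$ and the order of each $U_{ij}$ lie in
$[k,k+\Delta]$.

\emph{Main rows and main columns.} By~\eqref{eq:entries}, the contribution is
$\sum\varphi_{1/\sqrt{\bar k}}(A_{ij})^2$. By~\eqref{eq:rescale},
$\varphi_{1/\sqrt{\bar k}}(A_{ij})\le\varphi(U_{ij})+\Delta/\sqrt k$, which is
acceptable.

\emph{Border rows and border columns.} This block has squared norm
$\sum\|E_{ij}\|^2$, and $\|E_{ij}\|\le\varphi(U_{ij})+d_{ij}/\sqrt k$. A
$\Delta\times\Delta$ sign matrix divided by $\sqrt n$ has squared norm
$\Delta^2/n$. So the contribution is
$O(\sum\varphi(U_{ij})^2+\Delta^2/k)$.

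\emph{Border rows and main columns.} The border rows from the diagonal $\gamma$
meet the column $(j,t,v)$ in $\rho^{-1/2}h_{ti}$ times the $v$-th column of
$P_{ij}R_{ij}C_{ij}$, where $i=j-\gamma$. The contribution is therefore
\[\sum_{j-i\in\Gamma}\varphi_\lambda(P_{ij}R_{ij}C_{ij})^2,
\qquad\lambda=(\rho\bar k)^{-1/2}.\]
Fix a bordered cell, and abbreviate $d=d_{ij}$, $m=k+d$, $N=N_{j-i}$ and
$V=[\,C_{ij}\ E_{ij}\,]^T$. Both $P_{ij}$ and $V$ have orthonormal columns, and
by~(iii) one of them is $\eta_{ij}$-closed. So, for a suitable $R_{ij}$, either
$P_{ij}R_{ij}V^T$ or its transpose has the form $V_1V_2^T$, where:
\begin{itemize}
\item $V_1$ has orthonormal columns and is within $\eta_{ij}$ of a multiple
$M_1$ of a selector;
\item $V_2$ is the other one of $P_{ij}$ and $V$, and is within
$\varepsilon_{ij}$ of a multiple $M_2$ of a sign matrix.
\end{itemize}
If $V_2=V$, the two multipliers are $(d/N)^{1/2}$ and $m^{-1/2}$, and
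$\varepsilon_{ij}=\varphi(U_{ij})$. If $V_2=P_{ij}$, they are $(d/m)^{1/2}$ and
$N^{-1/2}$, and $\varepsilon_{ij}=\varphi_{1/\sqrt N}(P_{ij})$. In both cases
$M_1M_2^T$ is a sign matrix multiplied by $\mu=(d/(Nm))^{1/2}$. Since $M_1$ has
operator norm at most $1+\eta_{ij}\le2$,
\[\|V_1V_2^T-M_1M_2^T\|
\le\|(V_1-M_1)V_2^T\|+\|M_1(V_2-M_2)^T\|\le\eta_{ij}+2\varepsilon_{ij}.\]
By~\eqref{eq:rescale}, changing from $\mu$ to $\lambda$ costs at most
\[|\lambda-\mu|\sqrt{Nm}=\left|\sqrt{\frac{Nm}{\rho\bar k}}-\sqrt d\,\right|
\le\frac{|d-N/\rho|}{\sqrt d}+\sqrt{\frac N\rho}\;\frac\Delta k\,.\]
Now square and sum over the bordered cells. We have
$\sum\varepsilon_{ij}^2\le\sum\varphi(U_{ij})^2+\sum\varphi(P_\gamma)^2$, and
the last term above contributes $\Delta^3/k^2\le\Delta^2/k$.

The fourth block is treated in the same way, after transposing.
\end{proof}

We now choose the ingredients. From here on, $n_0$ is a large multiple of $4$,
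and
\[g:=f(n_0)^2,\qquad G:=g^2,\qquad a\equiv n_0\!\!\pmod G,\quad4\le a\le G.\]
By Lemma~\ref{lem:gaps}, $G=n_0^{o(1)}$, and every positive multiple of
$\sqrt g$ up to $n_0$ is in $\Had$. Note that $4\mid a$.

\begin{lemma}\label{lem:step}
Fix $\alpha>0$, let $n_0$ be sufficiently large in terms of $\alpha$, and let
$n_0^\alpha\le y\le n_0^{1/100}$. There are positive integers $\rho,w,Q$ with
\begin{gather*}
\rho=y\bigl(1+O(y^{-\beta/2})\bigr),\qquad w\le y,\qquad
w\equiv a+g\pmod G,\\
GQ\le y^5,\qquad\gcd\bigl(Q,\,2(w-1)\bigr)=1,
\end{gather*}
which have the following property. Call $k$ \emph{admissible} if
$k\equiv-g\pmod G$ and $Q\mid k$. Suppose that $n\le n_0$, that
$n\equiv a\pmod G$, and that $k\ge y^{21}$ is admissible with
\begin{equation}\label{eq:window}
y^2\le n/\rho^2-k\le k^{1/3}.
\end{equation}
Then Lemma~$\ref{lem:glue}$, with $\Gamma=\{0,1,2\}$, yields an orthogonal
matrix $\Omega$ of order $n$ such that
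\begin{equation}\label{eq:step}
\varphi(\Omega)^2\ll\delta(k+w)^2+y^{-\beta/5}.
\end{equation}
The unbordered cells may be filled with any scaled Hadamard matrices of
order~$k$.
\end{lemma}
\begin{proof}
We use $G=y^{o(1)}$ throughout.

\emph{The parameters.} By Proposition~\ref{prop:primes} there is a prime
$\ell\in[y^{\beta/4},2y^{\beta/4}]$ with
\[\ell\equiv a+g-1\pmod G,\qquad\ell\equiv-1\pmod{a+1}.\]
Put $w=\ell+1$ and $d_1=w-a$. Then $w\in\Had$ by
Proposition~\ref{prop:Paley}. Also $d_1\equiv g\pmod G$ and
$d_1\equiv1\pmod{a+1}$, so $a+1$ is coprime to $gd_1$.

Let $x=\sqrt{yd_1}$, so that $gd_1\le y^{\beta/2}\le x^\beta$.
Proposition~\ref{prop:primes} gives a prime
\[p\in[x,\,x+x^{1-\beta}],\qquad p\equiv-(a+1)\pmod{gd_1}.\]
In particular $p\equiv3\pmod4$. Let $q+1$ be the least multiple of $gd_1w$ that
exceeds $p$. Then $0\le q-p\le y^\beta$ and $(q+1)/w\in\Had$.
Lemma~\ref{lem:seed} gives an orthogonal matrix $P$ of order $N=(p+1)q$, with
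$\varphi(P)\le y^{-1/5}$, of which $w$ columns are $y^{-1/5}$-closed.

We have $N\equiv(-a)(-1)=a\pmod{gd_1}$. Hence $\rho:=(N-a)/d_1$ is a multiple
of $g$. It lies in $\Had$, and
\begin{equation}\label{eq:N}
N=w+(\rho-1)d_1,\qquad\rho=y\bigl(1+O(y^{-\beta/2})\bigr).
\end{equation}
Finally put
\[d_2=\ell\rho^2+g,\qquad d_3=d_2+G,\qquad Q=d_1d_2d_3/g^3.\]
Each of $d_1,d_2,d_3$ is congruent to $g$ modulo $G$, so $Q$ is an odd integer,
and $GQ\le y^5$. The prime $\ell$ does not divide $Q$, because $d_1<\ell$, while
$d_2\equiv g$ and $d_3\equiv g(g+1)\pmod\ell$.

Let $k$ be admissible and $d\in\{d_1,d_2,d_3\}$. Then $k+d$ is divisible by $G$
and by the odd number $d/g$, hence by $gd$. So $d$ and $(k+d)/d$ are both in
$\Had$. By Lemma~\ref{lem:kron}(a), there is a scaled Hadamard matrix $W_d$ of
order $k+d$ whose last $d$ rows and last $d$ columns are $0$-closed.

\emph{The cells.} By~\eqref{eq:window}, the number
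$n-\rho^2k-N-\rho d_2$ exceeds $\rho g$. It is divisible by $G$, and
$G\mid\rho g$. So we may write
\begin{equation}\label{eq:total}
n=\rho^2k+N+(\rho d_2+\nu G)+\rho d_4,
\end{equation}
where $0\le\nu<\rho$ and $d_4$ is a positive multiple of $g$. Fill the three
bordered diagonals as follows.
\begin{description}
\item[Diagonal $0$.] Let $U_{00}$ have order $k+w$ and
$\varphi(U_{00})=\delta(k+w)$. Put $W_{d_1}$ in the other $\rho-1$ cells. Take
$P_0=P$, as~\eqref{eq:N} permits, and let $P_{00}$ be its $w$ nearly closed
columns.
\item[Diagonal $1$.] Put $W_{d_3}$ in $\nu$ cells and $W_{d_2}$ in the others.
Let $P_1$ be a scaled Hadamard matrix of order $\rho d_2+\nu G$.
\item[Diagonal $2$.] Put a scaled Hadamard matrix of order $k+d_4$ in every
cell. Let $P_2$ be the scaled Kronecker product of Hadamard matrices of orders
$\rho$ and $d_4$, with the $\rho$ closed blocks given by
Lemma~\ref{lem:kron}(a).
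\end{description}
The Hadamard matrices required here exist, since their orders are multiples of
$g$ not exceeding $n_0$. Condition~(iii) holds with $\eta_{00}=y^{-1/5}$ and all
other $\eta_{ij}=0$. By~\eqref{eq:total}, the resulting matrix has order $n$.

It remains to estimate~\eqref{eq:glue}. Only $U_{00}$ and $P_0$ contribute to
the first two sums. The terms $(d_{ij}-N_{j-i}/\rho)^2/d_{ij}$ add up to
\[O(a^2/d_1)=O(y^{-\beta/5}),\qquad O(\rho G^2/d_2)=O(y^{-1/2}),\qquad0\]
on the three diagonals respectively; for the first we use $N/\rho=d_1+a/\rho$.
Lastly $\Delta\le\rho^2k^{1/3}\le k$, and
$\rho^2\Delta^2/k\le\rho^6k^{-1/3}\ll1/y$. This proves~\eqref{eq:step}.
\end{proof}

\section{Lower bounds on $D(n)$ and $\Rat(n)$}\label{sec:main}

We first iterate Lemma~\ref{lem:step}. The difficulty is to finish at an order
that is known to be in $\Had$. We choose this order in advance, and use the
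freedom in the first step to aim at it.

\begin{theorem}\label{thm:flat}
There is an absolute constant $c_0>0$ such that $\delta(n)\ll n^{-c_0}$ for all
positive multiples $n$ of $4$.
\end{theorem}
\begin{proof}
We bound $\delta(n_0)$ for large $n_0$. The admissible $k$ in
Lemma~\ref{lem:step} form a residue class modulo $GQ\le y^5$. Given
$n\equiv a\pmod G$ with $y^{25}\le n\le n_0$, we can therefore choose an
admissible $k$ with $y^2\le n/\rho^2-k\le y^2+y^5$. Then $n':=k+w$ satisfies
\begin{equation}\label{eq:descent}
n'\equiv a\!\!\pmod G,\qquad|n'-n/\rho^2|\le2y^5,\qquad
\delta(n)^2\ll\delta(n')^2+y^{-\beta/5}.
\end{equation}
Call the passage from $n$ to $n'$ a \emph{step at scale $y$}.

Now fix $\alpha=\beta^2/4000$ and $y=n_0^\alpha$, and let $\rho,w,Q$ be given by
Lemma~\ref{lem:step}. Apply Proposition~\ref{prop:primes} with
$x=y^{5/\beta}=n_0^{\beta/800}$ and modulus $GQ\le x^\beta$. It gives
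$h\in[x,3x]$ such that $h-1$ is prime and
\[h\equiv a\pmod G,\qquad h\equiv w\pmod Q.\]
Then $h-w$ is admissible, and $\delta(h)=0$ by Proposition~\ref{prop:Paley}.
Note that $h\ge y^{500}$.

Put $\tau=h+y^8$. Since $\rho\sim n_0^\alpha$, there is an integer $L$ with
$1\le L\ll1$ such that
\[y_*:=\left(\frac{n_0}{\tau\rho^{2L}}\right)^{1/2}
\quad\text{satisfies}\quad n_0^{1/200}\le y_*\le n_0^{1/100}.\]
One step at scale $y_*$ takes $n_0$ to
\[n_1=\frac{n_0}{y_*^2}\bigl(1+O(y_*^{-\beta/2})\bigr)+O(y_*^5)
=\rho^{2L}\bigl(\tau+O(1)\bigr),\]
where we used $\tau y_*^{-\beta/2}\ll n_0^{\beta/800-\beta/400}\le1$. Next take
$L-1$ steps at scale $y$, obtaining $n_2,\dots,n_L$. By~\eqref{eq:descent},
\[n_i=\rho^{2(L+1-i)}\bigl(\tau+O(y^5)\bigr)\qquad(1\le i\le L).\]
In particular all the $n_i$ lie in the range where these steps are allowed.

For the last step take $k=h-w$. Then $n_L/\rho^2-k=y^8+O(y^5)$, so
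\eqref{eq:window} holds, and~\eqref{eq:step} gives
$\delta(n_L)^2\ll y^{-\beta/5}$. As $L$ is bounded and $y_*\ge y$,
\eqref{eq:descent} now gives $\delta(n_0)^2\ll y^{-\beta/5}$. We may take
$c_0=\alpha\beta/10$.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, if $n\equiv r\pmod4$ with
$r\in\{0,1,2,3\}$, then
\[\Rat(n)\ge e^{-r/2}-O(n^{-c}).\]
\end{theorem}
\begin{proof}
We may assume that $n$ is large. For $r=0$ the result follows from
Theorem~\ref{thm:flat} and Lemma~\ref{lem:det}. Let $r\ge1$ and $n_0=n-r$.
Take $\rho,w,Q$ from Lemma~\ref{lem:step} with $y=n_0^{1/1000}$. We shall
choose $k$ so that $\Omega$ maps $r$ sign vectors almost to sign vectors, and
then use these vectors as a border.

\emph{The choice of $k$.} Put $x=n_0/\rho^2-y^2$, so that
$x\sim n_0^{0.998}$. Let $b_1$ be the least positive multiple of $gQ$ with
$gb_1^2\ge x$. Then $gb_1^2-x\ll x^{1/2}y^5$. Let $b_2$ be the least positive
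integer with
\[b_2\equiv1\pmod g,\qquad Q\mid b_2,\qquad gb_2^2\ge gb_1^2-x.\]
Then $b_2\ll x^{1/4}y^3$. The integer $k:=g(b_1^2-b_2^2)$ is admissible, and by
the minimality of $b_2$,
\[0\le x-k\le2b_2GQ\ll x^{1/4}y^8.\]
Hence~\eqref{eq:window} holds with $n_0$ in place of $n$.

We have $k=mm'$, where $m=\sqrt g\,(b_1+b_2)$ and $m'=\sqrt g\,(b_1-b_2)$ are
in $\Had$, and $m'/m=1-O(n^{-1/5})$. Lemma~\ref{lem:kron}(b) gives a Hadamard
matrix $Y$ of order $k$ and sign vectors $\xi,\zeta$ with
\[\xi^TY\zeta=k^{3/2}\bigl(1-O(n^{-1/5})\bigr).\]
Put $k^{-1/2}Y$ in every unbordered cell, and let $\Omega$ be the resulting
matrix of order $n_0$. Since $4\mid k+w$, Theorem~\ref{thm:flat}
and~\eqref{eq:step} give $\varphi(\Omega)\ll n^{-c}$ for some absolute
$c\in(0,1/5]$.

\emph{The border.} For $3\le\gamma\le r+2$, define vectors $\xi_\gamma$ and
$\zeta_\gamma$, indexed by the rows and columns of $\Omega$, by
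\[\xi_\gamma(i,s,u)=h_{s,i+\gamma}\,\xi_u,\qquad
\zeta_\gamma(j,t,v)=h_{t,j-\gamma}\,\zeta_v.\]
For the moment let their other $\Delta$ coordinates be zero.
By~\eqref{eq:entries},
\[\xi_\gamma^T\,\Omega\,\zeta_{\gamma'}
=\frac1\rho\sum_{i,j}\Bigl(\sum_sh_{s,i+\gamma}h_{sj}\Bigr)
\Bigl(\sum_th_{ti}h_{t,j-\gamma'}\Bigr)\,\xi^TA_{ij}\zeta.\]
This is zero if $\gamma\ne\gamma'$. If $\gamma=\gamma'$, only the cells on the
diagonal $\gamma$ contribute. They are unbordered, so the value is
$\rho^2k^{-1/2}\xi^TY\zeta$.

Now replace the zero coordinates by ones. Since $\Delta\le n^{1/2}$ and
$\Omega$ is orthogonal, each of these values changes by $O(n^{3/4})$. The
vectors $\xi_\gamma$ and $\zeta_\gamma$ thus form the columns of
$n_0\times r$ sign matrices $X$ and $Z$ with
\[X^T\Omega Z=n_0\bigl(I+O(n^{-1/5})\bigr).\]

Let $M$ be a sign matrix with $\|\Omega-n_0^{-1/2}M\|=\varphi(\Omega)$. Then
$n_0^{1/2}M^{-1}-\Omega^T$ has operator norm $O(n^{-c})$, and so
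\[Z^TM^{-1}X=n_0^{1/2}\bigl(I+O(n^{-c})\bigr).\]
By the Schur complement formula and Lemma~\ref{lem:det},
\[D(n)\ge\left|\det\begin{bmatrix}M&X\\ Z^T&J\end{bmatrix}\right|
=|\det M|\,\bigl|\det(J-Z^TM^{-1}X)\bigr|
\ge n_0^{n/2}\bigl(1-O(n^{-c})\bigr).\]
Since $(n_0/n)^{n/2}=e^{-r/2}+O(1/n)$, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:sharp}
As $n\to\infty$ through the multiples of $4$, $D(n)\sim n^{n/2}$.
\end{corollary}
\begin{proof}
Combine the case $r=0$ of Theorem~\ref{thm:main} with Hadamard's inequality.
\end{proof}

\begin{corollary}\label{cor:constant}
There is an absolute constant $\kappa>0$ such that $\Rat(n)\ge\kappa$ for every
$n\ge1$. For all sufficiently large $n$ we have $\Rat(n)>2/9$, and
$\Rat(n)>3/5$ if also $n\equiv0,1\pmod4$.
\end{corollary}
\begin{proof}
We have $e^{-3/2}>2/9$ and $e^{-1/2}>3/5$. Only finitely many $n$ remain, and
there is a nonsingular sign matrix of every order.
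\end{proof}

\begin{remark}
For $n\equiv2\pmod4$, Theorem~\ref{thm:main} shows that $D(n)$ is at least
$1/2-o(1)$ times the Ehlich--Wojtas bound. The best general constant recorded
in the recent survey~\cite[\S5.2]{EKLO} is $1/\pi$, under the assumption that
$n-2\in\Had$.
\end{remark}

\begin{remark}
The constant $e^{-r/2}$ is the most that can be obtained by bordering a
Hadamard matrix $A$ of order $n-r$ with $r$ columns $B$ and $r$ rows $C$.
Indeed, the columns of $A^{-1}B$ are unit vectors, so
$|\det(CA^{-1}B)|\le(n-r)^{r/2}$ by the Cauchy--Binet formula and Hadamard's
inequality. The $r\times r$ corner affects only lower-order terms. A different
last step would therefore be needed to reach $1/2$ for $r\in\{2,3\}$, or to
close the gaps in the last three rows of Table~\ref{tab:compare}. We leave
these questions open.
\end{remark}

\begin{remark}
The exponent $c$ given by our proof is very small, and we have not computed
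$\kappa$. For orders of practical size, the explicit bounds
of~\cite{BOS1,BOS2,BOS3} remain the ones to use.
\end{remark}

\begin{thebibliography}{99}
{\small
\bibitem{AJM} B. Alexeev, J. Jasper and D. G. Mixon,
Asymptotically optimal approximate Hadamard matrices, arXiv:2511.14653.

\bibitem{Barba} G. Barba,
Intorno al teorema di Hadamard sui determinanti a valore massimo,
\emph{Giorn.\ Mat.\ Battaglini} \textbf{71} (1933), 70--86.

\bibitem{BOS1} R. P. Brent, J. H. Osborn and W. D. Smith,
Lower bounds on maximal determinants of $\pm1$ matrices via the probabilistic
method, arXiv:1211.3248.

\bibitem{BOS2} R. P. Brent, J. H. Osborn and W. D. Smith,
Lower bounds on maximal determinants of binary matrices via the probabilistic
method, arXiv:1402.6817v6.

\bibitem{BOS3} R. P. Brent, J. H. Osborn and W. D. Smith,
Probabilistic lower bounds on maximal determinants of binary matrices,
arXiv:1501.06235.

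\bibitem{Craigen} R. Craigen,
Signed groups, sequences, and the asymptotic existence of Hadamard matrices,
\emph{J.\ Combin.\ Theory Ser.\ A} \textbf{71} (1995), 241--254.

\bibitem{Dita} P. Di\c{t}\u{a},
Some results on the parametrization of complex Hadamard matrices,
\emph{J.\ Phys.\ A} \textbf{37} (2004), 5355--5374.

\bibitem{DKKOS} D. \v{Z}. {\DJ}okovi\'c, I. S. Kotsireas, K. Kumar,
P. \'O Cath\'ain and J. Seberry,
Skew and symmetric Hadamard matrices, arXiv:2612.12658.

\bibitem{DJ} C. Du and Y. Jiang,
Golay complementary sequences of arbitrary length and asymptotic existence of
Hadamard matrices, arXiv:2401.15381.

\bibitem{EKLO} R. Egan, I. S. Kotsireas, S. London and P. \'O Cath\'ain,
Recent progress in the construction of Hadamard matrices, arXiv:2610.27175.

\bibitem{Ehlich1} H. Ehlich,
Determinantenabsch\"atzungen f\"ur bin\"are Matrizen,
\emph{Math.\ Z.} \textbf{83} (1964), 123--132.

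\bibitem{Ehlich2} H. Ehlich,
Determinantenabsch\"atzungen f\"ur bin\"are Matrizen mit $n\equiv3\bmod4$,
\emph{Math.\ Z.} \textbf{84} (1964), 438--447.

\bibitem{Fogels} E. Fogels,
On the zeros of $L$-functions, \emph{Acta Arith.} \textbf{11} (1965), 67--96.

\bibitem{Gallagher} P. X. Gallagher,
A large sieve density estimate near $\sigma=1$,
\emph{Invent.\ Math.} \textbf{11} (1970), 329--339.

\bibitem{Hadamard} J. Hadamard,
R\'esolution d'une question relative aux d\'eterminants,
\emph{Bull.\ Sci.\ Math.} \textbf{17} (1893), 240--246.

\bibitem{JM} P. Jaming and M. Matolcsi,
On the existence of flat orthogonal matrices, arXiv:1505.03668.

\bibitem{Kolpakov} A. Kolpakov,
Hadamard orders in short intervals, preprint, Hexagon 2612.00445v2 (2026).

\bibitem{Livinskyi} I. Livinskyi,
\emph{Asymptotic existence of Hadamard matrices},
M.Sc.\ thesis, University of Manitoba, 2012.

\bibitem{Mark} J. Mark,
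Sparse multi-base representations and asymptotic existence of Hadamard
matrices, preprint, aiXiv:2611.00465 (2026).

\bibitem{Orrick} W. P. Orrick,
Switching operations for Hadamard matrices,
\emph{SIAM J.\ Discrete Math.} \textbf{22} (2008), 31--50.

\bibitem{Paley} R. E. A. C. Paley,
On orthogonal matrices, \emph{J.\ Math.\ Phys.} \textbf{12} (1933), 311--320.

\bibitem{Rokicki} T. Rokicki, I. Kazmenko, J-C. Meyrignac, W. P. Orrick,
V. Trofimov and J. Wroblewski,
\emph{Large determinant binary matrices: results from Lars Backstrom's
programming contest}, unpublished report, 2010; quoted in~\cite{BOS1}.

\bibitem{Seberry} J. Seberry Wallis,
On the existence of Hadamard matrices,
\emph{J.\ Combin.\ Theory Ser.\ A} \textbf{21} (1976), 188--195.

\bibitem{TZ} J. Thorner and A. Zaman,
Refinements to the prime number theorem for arithmetic progressions,
\emph{Math.\ Z.} \textbf{306} (2024), article 54.

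\bibitem{Turyn} R. J. Turyn,
Hadamard matrices, Baumert-Hall units, four-symbol sequences, pulse
compression, and surface wave encodings,
\emph{J.\ Combin.\ Theory Ser.\ A} \textbf{16} (1974), 313--333.

\bibitem{Williamson} J. Williamson,
Hadamard's determinant theorem and the sum of four squares,
\emph{Duke Math.\ J.} \textbf{11} (1944), 65--81.

\bibitem{Wilson} R. M. Wilson,
Concerning the number of mutually orthogonal Latin squares,
\emph{Discrete Math.} \textbf{9} (1974), 181--198.

\bibitem{Wojtas} M. Wojtas,
On Hadamard's inequality for the determinants of order non-divisible by $4$,
\emph{Colloq.\ Math.} \textbf{12} (1964), 73--83.

\bibitem{Young} C. Young,
An asymptotic form of the Hadamard conjecture, arXiv:2612.12372.
}
\end{thebibliography}
\end{document}
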